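\documentclass[letterpaper,11pt]{scrartcl}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\X}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\textsc{Opt}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\title{Nearly tight bounds for $k$-server against weak adversaries in terms of the aspect ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $(h,k)$-server problem, an online algorithm with $k$ servers competes against an offline algorithm with only $h$. On uniform metrics, a constant fraction of extra servers yields a constant competitive ratio. Bienkowski, Byrka, Coester and Je\.z (2020) showed that on metrics with many distance scales, no number of extra servers does.

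We determine, up to doubly logarithmic factors, how the ratio grows with the number of scales. There are metrics of aspect ratio $\Delta$ on which every randomized algorithm has ratio $\Omega(\log^2\Delta)$, even with infinitely many servers. Conversely, on every metric of aspect ratio $\Delta$, a randomized algorithm with $O(h\log\log(h\Delta))$ servers has ratio $O(\log^2\Delta\cdot(\log\log(h\Delta))^2)$. For fractional algorithms, $(1+\epsilon)h$ servers suffice and the gap is a single $\log\log$ factor.
\end{abstract}

\section{Introduction}

In the $k$-server problem of Manasse, McGeoch and Sleator~\cite{MMS90}, an algorithm controls $k$ servers in a metric space $(\X,d)$. Points $r_1,r_2,\ldots$ are requested one at a time, and a server must reach each of them before the next one is revealed. The algorithm pays the distance that its servers travel.

\subsection{From Paging to General Metrics}

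On a uniform metric this is the paging problem, whose competitive ratio is $k$ for deterministic and $\Theta(\log k)$ for randomized algorithms. General metrics are by now understood as well. The work function algorithm is $(2k-1)$-competitive~\cite{KP95}, and a recent preprint shows that it is $k$-competitive~\cite{CKZ26}. For randomized algorithms, polylogarithmic bounds were first obtained through embeddings into hierarchically separated trees (HSTs)~\cite{BBMN15,BCLLM18}. Bubeck, Coester and Rabani~\cite{BCR23} proved a lower bound of $\Omega(\log^2k)$, which is matched in another recent preprint~\cite{Ope26}.

\subsection{Weak Adversaries}

Much less is known when the offline algorithm has only $h\le k$ servers. We write $\cR_\X(h,k)$ and $\cF_\X(h,k)$ for the best ratios of randomized and of fractional algorithms for this \emph{$(h,k)$-server problem}. In the related \emph{$\infty$-server problem}~\cite{CKL17}, both sides have an unlimited supply of servers at a common source.

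For $k=(1+\epsilon)h$, the ratio is a constant on uniform metrics~\cite{ST85}, on weighted stars~\cite{You94} and on trees of bounded depth~\cite{BEJK19}. On HSTs of depth $D$ it is $O(D\log(1/\epsilon))$~\cite{BCLLM18,BGMN19}. Bienkowski et al.~\cite{BBCJ20} proved that some dependence on the depth is necessary: on trees of depth $D$, the ratio is $\Omega(\log D)$ however large $k$ is. In terms of $h$, their bound is $\Omega(\log\log h)$.

Thus extra servers remove the difficulty that comes from the number of servers, but not the one that comes from the number of distance scales. In a general metric, the number of scales is $\log\Delta$, where the \emph{aspect ratio} $\Delta$ is the largest distance divided by the smallest. This raises two questions.
\begin{description}
\item[Price of scales:] \emph{How fast must the ratio grow with $\Delta$ when $k$ is unlimited?}
\item[Price of geometry:] \emph{Can the bound $O(\log\Delta)$ for HSTs be achieved on all metrics?}
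\end{description}
The construction of~\cite{BBCJ20} uses a new scale for every level of the tree, so it gives at most $\log\log\Delta$. From above, one gets $O(\Delta)$ by treating the metric as uniform, and $O(\log^2h)$ by ignoring the extra servers~\cite{Ope26}.

\subsection{Our Results}

We show that the price is quadratic in the number of scales. In particular, the answer to the second question is negative.

\begin{theorem}\label{thm:lower}
For every sufficiently large $\Delta$, there are a metric space $\X$ of aspect ratio at most $\Delta$ and a number $h_0=2^{O(\log^7\Delta)}$ such that
$\cR_\X(h,k)\ge\cF_\X(h,k)=\Omega(\log^2\Delta)$ for all $k\ge h\ge h_0$.
\end{theorem}

\begin{theorem}\label{thm:upper}
There is a constant $C$ such that for every metric space $\X$ of aspect ratio at most $\Delta$, every $h$ and every $\epsilon\in(0,1]$,
\begin{enumerate}
\item[(a)] $\cF_\X(h,k)=O\big(\epsilon^{-2}\log^2\Delta\cdot\log\log(h\Delta/\epsilon)\big)$ if $k\ge(1+\epsilon)h$;
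\item[(b)] $\cR_\X(h,k)=O\big(\log^2\Delta\cdot(\log\log(h\Delta))^2\big)$ if $k\ge Ch\log\log(h\Delta)$.
\end{enumerate}
\end{theorem}

For $h_0\le h\le 2^{\mathrm{polylog}\,\Delta}$ and constant $\epsilon$, the two theorems match up to a factor $O(\log\log\Delta)$ for fractional algorithms, and up to its square for randomized ones. Theorem~\ref{thm:upper} makes no assumption on the size or the dimension of $\X$. Its dependence on $h$ is doubly logarithmic, whereas without extra servers the ratio is $\Omega(\log h)$ already for paging. The lower bound extends to unlimited supply.

\begin{corollary}\label{cor:infty}
The randomized competitive ratio of the $\infty$-server problem is $\Omega(\log^2\Delta)$ on some unweighted graph of diameter $O(\Delta)$.
\end{corollary}

Both proofs concern the \emph{forecast} of a random request sequence: the expected number of future requests to a point, viewed as a function of the point. If the forecast is always Lipschitz, an online server cannot profit from moving. The question is how much a server that knows the future can profit.

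For the lower bound, we issue nested bursts of requests at $w=\Theta(\log\Delta)$ scales. Each burst is tilted by a random sign along one coordinate of an $\ell_\infty$ space. An offline server leans by a $1/w$ fraction toward each coming burst, which over $w$ scales gains a constant factor. It starts to lean $w$ bursts in advance, and in $\ell_\infty$ all these moves together cost as much as one of them. Its speed is therefore $1/w^2$. We then amplify the gain recursively, in the spirit of~\cite{BBCJ20}. Collecting small gains from random fluctuations over many scales is also the theme of~\cite{BCR23}.

For the upper bound, we use minimax and compactness, as in~\cite{Ope26}, and then LP duality. This reduces the problem to a statement about Lipschitz forecasts, which we prove without partitioning the metric. The proof shows that the algorithm exists, but does not make it efficient.

\subsection{Preliminaries}

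An algorithm is $\rho$-competitive if on every request sequence its expected cost is at most $\rho\cdot\OPT$ plus a constant, where $\OPT$ is the optimal cost with $h$ servers. We assume that $\Delta\ge2$, that all nonzero distances lie in $[1,\Delta]$, and that all servers start at a point $o$. Iterated logarithms are taken to be at least $1$.

A \emph{fractional} algorithm deterministically maintains a measure of mass $k$ that has mass at least $1$ at the current request, and pays the transport cost. Taking expectations turns a randomized algorithm into a fractional one, so $\cF_\X\le\cR_\X$. By postponing moves, any algorithm can be made \emph{lazy}, that is, moving mass only to the current request. Offline, fractions do not help, because the optimum is a minimum-cost flow~\cite{CKPV91}.

We write $z_+=\max\{z,0\}$ and $\clip(z,a,b)=\min\{b,\max\{a,z\}\}$. Expectation conditioned on the information at time $t$ is denoted by $\E_t$, and a process is \emph{adapted} if its value at time $t$ is determined by this information.

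\section{Proof of the lower bound}

A \emph{gadget} of \emph{weight} $L$ consists of a countable metric space $\Omega$ with nonzero distances at least $1$, a probability measure $\gamma$ on $\Omega$, and a finite adapted sequence of random sets $S_t\subseteq\Omega$, called \emph{rounds}. We require that every point lies in $L$ rounds in expectation, and that the forecast
\[
\varphi_t(y)=\E_t\,|\{s\ge t: y\in S_s\}|
\]
is always $1$-Lipschitz and at most $2L$.

A \emph{plan} of mass $x$ is a sequence of measures $\xi_t\gamma$, one for each round, that starts from $x\gamma$ and finally returns to $x\gamma$. It may depend on the entire random outcome. For random functions $g_t$ on $\Omega$, let
\[
\langle g\rangle=\frac1L\,\E\sum_t\int_{S_t}g_t\,d\gamma
\]
be their average over the requests. The main lemma gives a plan that barely moves and still has twice its fair share of mass at the requests.

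\begin{lemma}\label{lem:gain}
There is a constant $B\ge2$ such that for every integer $w\ge54$ there is a gadget of weight $3\le L\le2^{O(w)}$, with forecasts at most $4L/3$, and a plan of mass $1$ satisfying two properties:
\begin{enumerate}
\item[(a)] its transport cost is $O(L/w^2)$;
\item[(b)] $\langle\min\{\xi,B\}\rangle\ge2$.
\end{enumerate}
The measure $\gamma$ is a product of $O(w^6)$ discrete Gaussians of width at most $L$.
\end{lemma}

\begin{proof}
The rounds are organized by an ordered tree of depth $w$. Let $m=\lceil\log_2w\rceil$. A node of depth $i<w$ has $b_i$ children, where $b_i=8w^2$ if $m$ divides $i$, and $b_i=8$ otherwise. Set
\[
\ell_{w-1}=w,\qquad \ell_{i-1}=b_i\ell_i/2,\qquad L=b_0\ell_0=2^{O(w)}.
\]
For a child $c$ of a node of depth $i$, write $\ell_c=\ell_i$.

Internal nodes of depth divisible by $m$ are \emph{heads}. The \emph{block} of a head consists of its descendants $1$ to $m$ levels below it. Every node $c$ other than the root gets a coordinate. Two nodes share a coordinate exactly if they have the same depth and the same position in their blocks. This gives $O(w\cdot w^28^m)=O(w^6)$ coordinates. Let $\Omega$ be the integer lattice on these coordinates with the $\ell_\infty$ metric. Under $\gamma$ the coordinates are independent, and $y_c=n$ has probability proportional to $\exp(-n^2/2\ell_c^2)$.

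\paragraph{The rounds.}
Each node $c$ gets its own independent uniform sign $\chi_c$. We define for each node $u$ an integer function $f_u\ge0$ on $\Omega$, starting with the constant $L$ at the root. If $u$ has depth $i<w$, then $f_u\le b_i\ell_i$, and we cut it into slices $f_{u,s}=\clip(f_u-s\ell_i,0,\ell_i)$. The children of $u$, from left to right, get the indices $s=b_i-1,\ldots,0$. For the child $c$ of index $s$, let
\begin{equation}\label{eq:rec}
f_c=f_{u,s}+\clip(\chi_cy_c,\,-f_{u,s+1},\,f_{u,s+1}).
\end{equation}
We call $f_{u,s+1}$ the \emph{margin} of $c$. Where it is positive, $f_{u,s}=\ell_i$. Hence $0\le f_c\le2\ell_i$.

We traverse the tree depth-first and reveal $\chi_c$ on entering $c$. At a leaf $t$ we issue the rounds $\{f_t\ge j\}$ for $j=2w,\ldots,1$. The last term of~\eqref{eq:rec} has mean zero. So on entering $u$, the expected number of rounds below $u$ that contain $y$ is $f_u(y)$. In particular, the weight is $L$.

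Let $u_0,\ldots,u_w$ be the path to the current leaf, let $s_i$ be the index of $u_{i+1}$, and put
\[
H_i=\sum_{j<i}s_j\ell_j,\qquad g_i=f_{u_i}+\sum_{j<i}\min\{f_{u_j},s_j\ell_j\}.
\]
Induction on $i$ gives $f_{u_i}=(g_i-H_i)_+$ and, with $c=u_{i+1}$, $H=H_{i+1}+\ell_i$ and $\mu=\min\{\ell_i,g_i-H\}$,
\[
g_{i+1}=\begin{cases}g_i&\text{if }g_i\le H,\\ H+\clip(\chi_cy_c,-\mu,\mu)&\text{otherwise.}\end{cases}
\]
This is a continuous piecewise linear function of $(g_i,y_c)$. Each piece depends on at most one of the two arguments, with slope $\pm1$. Therefore every $g_i$ is $1$-Lipschitz in $\ell_\infty$. The forecast in round $j$ of the leaf is $\min\{g_w,H_w+j\}$. It is $1$-Lipschitz and at most $L+\sum_i2\ell_i\le4L/3$.

\paragraph{The plan.}
Fix all signs; the estimates below hold for every choice. The plan is the law of a random particle. Let $\sigma=54/w$ and $A_c=\sigma\ell_c$, which is an integer. Draw $Y$ from $\gamma$, and let $Z_c=\chi_cY_c$. Define \emph{values} $v_u$ by the recursion~\eqref{eq:rec}, with $Z_c+A_c$ in place of $\chi_cy_c$. A node is \emph{relevant} if its margin in this recursion is positive.

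Number the leaves from left to right. Draw $U$ uniformly from $\{0,\ldots,w^2-1\}$, and define the particle's clock by
\[
\tau_t=U+\sum_{s<t}v_s,\qquad n_t=\lfloor\tau_t/w^2\rfloor .
\]
If a relevant node $c$ has the leaves $t',\ldots,t''$, its \emph{shift} at leaf $t$ is
\[
a_c(t)=\big(A_c-\dist(n_t,[n_{t'},n_{t''+1}])\big)_+ .
\]
Other nodes have shift $0$. A node is \emph{live} at $t$ if the head of its block is an ancestor of $t$, so each coordinate belongs to exactly one live node. During leaf $t$, the particle has coordinate $Y_c+\chi_ca_c(t)$ for each live $c$. It starts and ends at $Y$. The relevant nodes on the path to $t$ are live and fully shifted. Hence $f_t$ equals $v_t$ at the position of the particle.

\paragraph{Growth of the values.}
Let $M_i$ be the expected total value at depth $i$, and $N_i$ the expected number of nodes of positive value there. The margin $\mu\le\ell_c$ of a node $c$ is independent of $Z_c$. Given $\mu$,
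\[
\E\clip(Z_c+A_c,-\mu,\mu)=\sum_{j=0}^{A_c-1}\Pr[-\mu\le Z_c+j<\mu]\in[\sigma\mu/12,\ \sigma\mu],
\]
because every integer of absolute value at most $2\ell_c$ has probability between $1/(24\ell_c)$ and $1/(2\ell_c)$. For a node $u$ of depth $i$, the margins of the children sum to $(v_u-\ell_i)_+$, and at most $\lceil v_u/\ell_i\rceil$ children have positive value. Thus
\[
\tfrac{\sigma}{12}(M_i-\ell_iN_i)_+\le M_{i+1}-M_i\le\sigma M_i,\qquad N_{i+1}\le N_i+M_i/\ell_i .
\]
Since $b_i\ge8$ and $b_{i+1}\ell_{i+1}=2\ell_i$, induction gives $b_i\ell_iN_i\le\frac83M_i$. So $M_{i+1}\ge(1+\sigma/18)M_i$, and
\begin{equation}\label{eq:growth}
4L\le M_w\le e^{54}L .
\end{equation}
A node $u$ of depth $i$ has at most $v_u/\ell_i$ relevant children. Let $W_c$ be the total value of the leaves of $c$. The same upper bound on the growth gives
\begin{equation}\label{eq:relevant}
\E\sum_{c\text{ relevant}}\ell_c=O(wL),\qquad
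\E[W_c\mid\text{coordinates up to the depth of }c]=O(\ell_c).
\end{equation}

\paragraph{Property (a).}
From one leaf to the next, every shift changes by at most $n_{t+1}-n_t$. In $\ell_\infty$, these changes together cost at most $M_w/w^2$ in expectation. In addition, the shifts of a block are set on entering its head and removed on leaving it. For a head of depth $i$ this costs at most $2\sigma\ell_i$, and nothing if its value is $0$. At such depths $\ell_iN_i\le M_w/(3w^2)$. Summing over at most $w$ depths gives $O(L/w^2)$.

\paragraph{Property (b).}
Fix a leaf $t$ and condition on $\tau_t\bmod w^2$, which is independent of $Y$. Order the live nodes, and hence the coordinates, as follows. First come the nodes on the path to $t$, from the top. Then come the other live nodes, block by block, starting with the deepest block. Within a block, they are sorted by how close their nearest leaf is to $t$, with ancestors first in case of a tie.

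We claim that $a_c(t)$ depends only on coordinates before $c$. For a path node, it depends only on the ancestors of $c$. For any other node, it also depends on the values of the leaves outside $c$ that lie between $t$ and $c$, possibly including $t$. An ancestor of such a leaf is a path node, or an earlier node of the block of $c$, or uses a coordinate of a deeper block. This proves the claim.

So the map from $Y$ to the position of the particle is triangular, and hence a bijection. Let $\zeta_t$ be the conditional density of the position with respect to $\gamma$, evaluated at the position. Then
\[
\ln\zeta_t=\frac{V_t}2+\sum_{c\text{ live}}\frac{a_c(t)Z_c}{\ell_c^2},\qquad\text{where } V_t=\sum_{c\text{ live}}\frac{a_c(t)^2}{\ell_c^2}.
\]
We show that $\E\sum_tv_t(\ln\zeta_t)_+=O(L)$ by bounding three parts.
\begin{itemize}
\item The leaves $t$ with $a_c(t)>0$ have total value at most $W_c+2w^2A_c+2w=W_c+O(w\ell_c)$. By~\eqref{eq:relevant}, $\E\sum_tv_tV_t=O(\sigma^2w^2L)=O(L)$.
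\item The terms of path nodes contribute at most $\sigma\,\E\sum_{c\text{ relevant}}W_c|Z_c|/\ell_c$. Relevance of $c$ is independent of $Z_c$, so by~\eqref{eq:relevant} this is $O(\sigma wL)=O(L)$.
\item Given the path coordinates, $v_t$ is fixed, and the other terms are martingale differences in our order. Their sum has second moment $O(\E V_t)$ under this conditioning. So they contribute $O(\E\sum_tv_t(1+V_t))=O(L)$.
\end{itemize}
By Markov's inequality, $\E\sum_tv_t\one\{\zeta_t>B\}\le2L$ for a large constant $B$. The density $\xi_t$ is the average of the conditional densities, and $\min\{\cdot,B\}$ is concave. With~\eqref{eq:growth} we get
\[
\sum_t\int f_t\min\{\xi_t,B\}\,d\gamma\ \ge\ \E\sum_tv_t\one\{\zeta_t\le B\}\ \ge\ 2L.\qedhere
\]
\end{proof}

Next we amplify the gain. The \emph{full cost} of a plan is its transport cost plus $\sum_t\gamma\{y\in S_t:\xi_t(y)<1\}$. Let $\Gamma(x)$ be the infimum of the expected full cost over plans of mass $x$, divided by $L$. Since mass can stay put, $\Gamma$ is nonincreasing and vanishes for $x\ge1$.

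\begin{lemma}\label{lem:amplify}
For every integer $W\ge2$ there is a gadget of weight $2^{O(W)}$ with $\Gamma(W^{-2})=O(W^{-2})$, in which some set of $2^{O(W^7)}$ points has measure at least $3/4$.
\end{lemma}

\begin{proof}
We describe how to wrap a gadget $(\Omega',d',\gamma')$ of weight $L'$ in the gadget $(\Omega,d,\gamma)$ of Lemma~\ref{lem:gain}. Take $\Omega\times\Omega'$ with the metric $3L'd+d'$ and the product measure. Replace each outer round $S_t$ by the rounds $S_t\times S'_s$ of an independent copy of the inner gadget. The weight is $LL'$, and the forecast is
\[
L'\,\E_t\varphi_{t+1}(y)+\one\{y\in S_t\}\,\varphi'_s(y').
\]
This is $1$-Lipschitz and at most $\frac43LL'+2L'\le2LL'$, so we obtain a gadget.

Let $\kappa=1/(4B^2)$. Move a $\kappa$ fraction of the mass $x$ by the plan of Lemma~\ref{lem:gain}. In round $t$, the fiber over $y$ then has constant density at least $x\eta_t(y)$, where $\eta=1-\kappa+\kappa\min\{\xi,B\}$. Run an inner plan in each fiber with $y\in S_t$. For some constant $C$, the new function $\Gamma$ and the inner one $\Gamma'$ satisfy
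\begin{equation}\label{eq:wrap}
\Gamma(x)\le Cx/w^2+\langle\Gamma'(x\eta)\rangle .
\end{equation}
From $1/(1+z)\le1-z+2z^2$ for $z\ge-1/2$ we get $\langle1/\eta\rangle\le q$, where $q=1-\kappa/2<1$.

Start with one point and one round, so that $\Gamma(x)\le\beta/x$ with $\beta=1$. As only $x<1$ matters, \eqref{eq:wrap} replaces $\beta$ by $q\beta+C/w^2$. This is at most $\frac{1+q}2\beta$ for some $w=O(\beta^{-1/2})$. Repeat until $\beta\le W^{-2}$. The parameters $w$ used so far sum to $O(W)$.

From now on we maintain a bound $\Gamma(x)\le\delta+\beta/x$, starting with $\delta=0$ and $\beta=W^{-2}$. Use~\eqref{eq:wrap} for $x\le w\sqrt\beta$ and monotonicity for larger $x$. This replaces $\beta$ by $q\beta$ and increases $\delta$ by $(C+1)\sqrt\beta/w$. In step $n=0,1,\ldots$, take $w=\max\{54,\lceil Wq^{n/4}\rceil\}$, so that $\delta$ grows by $O(q^{n/4}/W^2)$. After $O(\log W)$ steps, $\beta\le W^{-4}$ and $\delta=O(W^{-2})$. These parameters $w$ also sum to $O(W)$.

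Hence the weight is $2^{O(W)}$. There are $O(W^6)$ Gaussian coordinates, each of width $2^{O(W)}$, so a box of side $2^{O(W)}$ has measure at least $3/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Apply Lemma~\ref{lem:amplify} with $W=\Theta(\log\Delta)$ such that $2L\le\Delta$. Let $F$ be the set it provides, and $N=4W^2|F|$. Give each $y\in F$ a set of $n_y=\lfloor N\gamma(y)\rfloor$ \emph{twins}. They are at distance $1$ from $y$ and from each other, and inherit all other distances from $y$. There are at least $N/2$ twins. Truncate all distances at $2L$. The space $\X$ consists of $o$ and infinitely many copies of this space, all at distance $2L$ from each other.

Fix a fractional algorithm. The request sequence consists of epochs. Each epoch selects a copy that holds online mass at most $1$, and plays the gadget there. In round $t$, every twin of every $y\in S_t\cap F$ is requested once.

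To bound the online cost, give $y$ and its twins the price $\varphi_t(y)$ in round $t$, reduced by $1$ for twins already requested in this round. Points outside the copy have price $0$. Prices are nonnegative and $2$-Lipschitz. The total price of the online mass starts at no more than $L$ in expectation. It drops by at least $1$ with each request, does not grow in expectation between rounds, and grows by at most twice the cost of any move. The expected number of requests is at least $LN/2$, so an epoch has expected online cost $\Omega(LN)$.

The offline algorithm brings $h_0=5|F|$ servers to the copy, at cost $2Lh_0=O(LN/W^2)$. A mass of $4|F|=N/W^2$ follows the plan of Lemma~\ref{lem:amplify} scaled by $N$, with the mass of each point spread evenly over its twins, if it has any. One more server stays with each $y\in F$. If $\xi_t(y)\ge1$, all twins of $y$ are covered. Otherwise the extra server visits them at cost at most $N\gamma(y)$. So an epoch has expected offline cost $O(LN/W^2)$. Over many epochs, the ratio is $\Omega(W^2)$.
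\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infty}]
The online mass outside $o$ is at most the cost paid so far. So a nearly empty copy exists also for $k=\infty$, and the proof above applies. All distances in $\X$ are integers. Joining every two points by a path of that length embeds $\X$ in a graph of diameter $O(\Delta)$, and a lazy algorithm does not use the new vertices.
\end{proof}

\section{Proof of the upper bound}

We first consider rewards instead of requests. Let $\X$ and the probability space be finite, and let $N\ge\max\{\Delta,16\}$. A \emph{reward process} is an adapted sequence $\alpha_1,\ldots,\alpha_N\colon\X\to[0,1]$ whose forecast $\varphi_t=\E_t\sum_{s\ge t}\alpha_s$ is always $1$-Lipschitz. Rewards after time $N$ are zero.

The main lemma reweights the rewards in hindsight, keeping most of each reward in conditional expectation. Afterwards, even a server that knows the future can outearn the point $o$ only by moving a proportional distance.

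\begin{lemma}\label{lem:hindsight}
For every reward process and every $\delta\in(0,1]$ there are random functions $\kappa_t\ge0$ and $0\le\Psi_t\le O(\delta^{-2}\Delta\log\Delta)$ on $\X$, not necessarily adapted, satisfying three properties:
\begin{enumerate}
\item[(a)] $\kappa_t(y)\alpha_t(y)\le\alpha_t(o)+\Psi_{t+1}(y)-\Psi_t(y)$;
\item[(b)] $\E_t\kappa_t(y)\ge1-\delta$;
\item[(c)] there are events $G_t(y)$ with $\Pr_t[G_t(y)]\ge1-N^{-2}$ such that on $G_t(y)\cap G_t(y')$,
\[
|\Psi_t(y)-\Psi_t(y')|\le O(\delta^{-2}\log^2\Delta\cdot\log\log N)\cdot d(y,y').
\]
\end{enumerate}
\end{lemma}

Its proof needs a version of the rewards from which the noise below a scale $\ell$ has been removed. We obtain it by paying out \emph{expected} rewards in advance, in portions of about $\ell$. Nearby points must be paid at nearly the same times. The soft threshold that achieves this is inspired by private partitions in differential privacy~\cite{DNRR15}.

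\begin{lemma}\label{lem:clock}
There is a number $1\le P=O(\log\log N)$ such that for every reward process and every $\ell\ge1$, there are adapted functions $\lambda_t,q_t$ with $q_{N+1}=0$ and $q_t=\alpha_t-\lambda_t+\E_tq_{t+1}$ satisfying two properties:
\begin{enumerate}
\item[(a)] $0\le\lambda_t\le3\ell$, $0\le q_t\le2\ell$, and $q_t$ is $14$-Lipschitz;
\item[(b)] there are events $G_t(y)$ with $\Pr_t[G_t(y)]\ge1-N^{-3}$ such that on $G_t(y)\cap G_t(y')$, every interval $I\subseteq[t,N]$ has
\[
\sum_{s\in I}|\lambda_s(y)-\lambda_s(y')|\le P\,d(y,y')\Big(1+\frac1\ell\sum_{s\in I}\big(\lambda_s(y)+\lambda_s(y')\big)\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For an end time $e$, let $V^e_e=0$ and $V^e_s=\min\{\ell,\ \alpha_s+\E_sV^e_{s+1}\}$ for $s<e$. This is nondecreasing in $e$. We have $V^e_s-\varphi_s=\min\{\ell-\varphi_s,\ \E_s(V^e_{s+1}-\varphi_{s+1})\}$. By induction this difference is $1$-Lipschitz, so $V^e_s$ is $2$-Lipschitz.

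For a time $t$, let $2^\nu$ be the largest power of two dividing $t$. Define the interval $J_t=(t-2^\nu,t+2^\nu)$ and the adapted, $2$-Lipschitz \emph{score}
\[
\sigma_t=\max\{V_s^{t+2^\nu}: s\in J_t,\ s\le t\}.
\]
At a given point, call $t$ \emph{full} if $\sigma_t=\ell$ and \emph{active} if $\sigma_t>\ell/2$.

Let $p\ge1$ be a parameter fixed below. Let $\theta(z)=0$ for $z\le0$, and let $\theta$ have derivative $\min\{1,e^{p(z/\ell-1)}\}$ for $z>0$. Then $\theta$ is convex, $z-\ell\le\theta(z)\le z_+$, and $\theta'\le(p/\ell)\theta+e^{-p}$. Going backward in time, define
\[
Q_t=\alpha_t+\E_tq_{t+1},\qquad \lambda_t=\theta\big(Q_t-6(\ell-\sigma_t)\big),\qquad q_t=Q_t-\lambda_t .
\]

\paragraph{Property (a).}
Fix a point. Let $U_s=0$ if $s$ is full or $s=N+1$, and $U_s=\alpha_s+\E_sU_{s+1}$ otherwise. We show $U_s\le\ell$ by backward induction. Let $e$ be minimal with $V_s^e=\ell$, and let $t\in[s,e)$ be divisible by the largest power of two. Then $[s,e)\subseteq J_t$, so $t$ is certain to be full. If there is no such $e$, let $t=N+1$. In both cases $t$ is known at time $s$, $U_t=0$, and $V_s^t<\ell$. If $t=s$, we are done. Otherwise, the induction hypothesis gives $U_{s'}\le V^t_{s'}$ for $s'=t,\ldots,s+1$ in turn. Hence $U_s\le\alpha_s+\E_sV^t_{s+1}=V^t_s<\ell$.

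At full times $q_t\le\ell$, and therefore $q_s\le U_s+\ell\le2\ell$ at all times. So $0\le\lambda_t\le Q_t\le3\ell$. It also follows that the argument of $\theta$ is positive only at active times.

The map $(Q,z)\mapsto Q-\theta(Q-z)$ is nondecreasing in both arguments and commutes with adding a constant to both. It is therefore $1$-Lipschitz in the maximum norm. It sends the pair consisting of $Q_t-\varphi_t=\E_t(q_{t+1}-\varphi_{t+1})$ and $6(\ell-\sigma_t)-\varphi_t$ to $q_t-\varphi_t$. By induction, all three functions are $13$-Lipschitz. Thus $q_t$ is $14$-Lipschitz and the argument of $\theta$ is $26$-Lipschitz. By convexity of $\theta$,
\begin{equation}\label{eq:step}
|\lambda_t(y)-\lambda_t(y')|\le26\,d(y,y')\sum_{z\in\{y,y'\}}\Big(\frac p\ell\lambda_t(z)+e^{-p}\,\one\{t\text{ is active at }z\}\Big).
\end{equation}

\paragraph{Property (b).}
We count the active times at a fixed point $y$. Let $\tau=\tau_t$ be the first time with $\lambda_t+\dots+\lambda_\tau\ge\ell$, or $N$ if there is none. Let $Z_t$ be the number of active times in $[t,\tau]$. By optional stopping,
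\[
\E_t\sum_{s=t}^\tau\alpha_s\le q_t+\E_t\sum_{s=t}^\tau\lambda_s\le6\ell .
\]
Consider the times $u$ with a given exponent $\nu$. Their intervals $J_u$ are disjoint, so all but one of those with $u\ge t$ lie in $[t,\infty)$. For such a $u$, let $s$ be the first time in $J_u$ with $V_s^{u+2^\nu}>\ell/2$. If $u\le\tau$ is active, then $s\le\tau$. Unrolling the recursion for $V$ from $s$ until time $\tau$ or the end of $J_u$ gives
\[
\frac\ell2\Pr\nolimits_t[u\le\tau\text{ and $u$ is active}]\le\E_t\Big[\sum_{i\in J_u\cap[t,\tau]}\alpha_i+\ell\,\one\{\tau\in J_u\}\Big].
\]
The right sides sum to at most $7\ell$. Summing over $\nu$ yields $\E_tZ_t\le15(1+\log_2N)$.

This holds for every starting time, and $\tau_t$ is nondecreasing in $t$. By Markov's inequality, each further $O(\log N)$ active times in $[t,\tau_t]$ occur with conditional probability at most $1/2$. So for some $M=O(\log^2N)$, the event $G_t(y)$ that $Z_s\le M$ for all $s\ge t$ has conditional probability at least $1-N^{-3}$. On this event, an interval $I\subseteq[t,N]$ contains at most $M(1+\sum_{s\in I}\lambda_s(y)/\ell)$ active times. Take $p=1+\ln M$ and sum~\eqref{eq:step} over $I$. This proves (b) with $P=26(p+1)$.
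\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hindsight}]
Let $w=\lceil\log_{16}\Delta\rceil$, $\ell_j=16^j$ and $T=250w/\delta^2$. For $0<j<w$, take $\lambda^j,q^j$ from Lemma~\ref{lem:clock} with $\ell=\ell_j$, and let $G_t(y)$ be the intersection of the corresponding events. At the two ends, put
\[
\lambda^0_t=\alpha_t,\quad q^0_t=0,\qquad\lambda^w_t=\alpha_t(o),\quad q^w_t=\varphi_t-\varphi_t(o).
\]
Then $q^j_t=\alpha_t-\lambda^j_t+\E_tq^j_{t+1}$ for all $j$.

Each point has a chain of $w$ buckets, which operate backward in time. The rewards of $o$ flow into bucket $w$, bucket $j$ feeds bucket $j-1$, and bucket $1$ pays for the rewards of the point. The contents of bucket $j$ are measured in units of $T\ell_j$. Omitting the point and the index $j$, define
\[
u_t=\frac{\lambda^j_t}{T\ell_j},\qquad v_t=\frac{\lambda^{j-1}_t}{T\ell_j},\qquad m_t=1+\frac{q^{j-1}_t-q^j_t}{T\ell_j},\qquad\bar m_t=\E_tm_{t+1}.
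\]
These are the nominal inflow, outflow and content. They satisfy $m_t=\bar m_t-v_t+u_t$, and $u_t,v_t,|m_t-1|\le3/T$.

The state of the bucket is a pair $z_t=(b_t,c_t)$. Here $b_t$ is the actual content, and $c_t$ is a gauge that opens a leak when the nominal inflow is too large. Let $\kappa^{w+1}_t=1$. For $j=w,\ldots,1$, set $z_{N+1}=(1,1)$ and
\begin{align*}
f_t&=(1-v_t/\bar m_t)\big(1-u_t(c_{t+1}-3)_+\big),\\
z_t&=f_t\,z_{t+1}+u_t\,(\kappa^{j+1}_t,1),\\
\kappa^j_t&=\min\{2,\ b_{t+1}/\bar m_t\}.
\end{align*}
The function $H(c)=(1-u_t(c-3)_+)\,c$ is increasing on $[0,4]$, and $H(4)+u_t\le4$. So $0\le c_t\le4$ and $0\le b_t\le2c_t$ by induction. We take
\[
\kappa_t=\kappa^1_t,\qquad\Psi_t=\sum_{j=1}^wT\ell_j\,b^j_t=O(T\Delta).
\]

\paragraph{Property (a).}
We have $T\ell_j(b^j_t-b^j_{t+1})\le\lambda^j_t\kappa^{j+1}_t-\lambda^{j-1}_t\kappa^j_t$, and the sum over $j$ telescopes.

\paragraph{Property (b).}
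For a random vector or scalar $x$, let $\|x\|_t^2=\E_t|x|^2+|\E_tx|^2$. We show by downward induction on $j$ that
\[
\|\kappa^j_t-1\|_t^2\le250\,(w+1-j)/T\qquad\text{for all }t.
\]
For $j=1$ the right side is $\delta^2$, which gives (b). Let $\eta\le1$ be the right side for $j+1$, and define
\[
F(m)=\eta m^2+R(m),\qquad R(m)=200m/T-5(1+3/T-m)^2 .
\]
On $[1-6/T,1+3/T]$, differentiation shows that $R(m)/m$ is nondecreasing, $R(m)/m^2$ is nonincreasing, and $F''\le-8$. Write $\one=(1,1)$. We prove
\begin{equation}\label{eq:inv}
\|z_t-m_t\one\|_t^2\le F(m_t)
\end{equation}
by backward induction on $t$. It holds at $N+1$ because $F(1)\ge0$. The step from $t+1$ to $t$ has four parts; write $\bar m=\bar m_t$.

\emph{Conditioning.} Let $x=z_{t+1}-m_{t+1}\one$, $\xi=m_{t+1}-\bar m$ and $\mu=\E_{t+1}x-\E_tx$. Then
\[
\|z_{t+1}-\bar m\one\|_t^2=\E_t\big[\|x\|_{t+1}^2+2\xi^2+2\xi\,\one\cdot\mu-|\mu|^2\big]\le\E_tF(m_{t+1})+4\E_t\xi^2\le F(\bar m).
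\]

\emph{Leak.} Up to a term that does not depend on $z$, $\|z-\bar m\one\|_t^2$ equals $\E_t|z-2\bar m\one|^2+|\E_tz|^2$. So it does not grow if we decrease $z\ge0$ without moving it away from $2\bar m\one$. Scaling $z$ down has this property as long as $|z-\bar m\one|^2\ge2\bar m^2$. This holds throughout the leak, which acts only if $c_{t+1}>3$ and scales by at least $1-3/T$.

\emph{Outflow.} Let $m'=\bar m-v_t$. The outflow scales the state by $m'/\bar m$. Its squared distance from $m'\one$ is then at most $(m'/\bar m)^2F(\bar m)\le F(m')$.

\emph{Inflow.} By the triangle and Cauchy--Schwarz inequalities, with $m_t=m'+u_t$,
\[
\|z_t-m_t\one\|_t^2\le\big(\sqrt{F(m')}+u_t\sqrt\eta\big)^2\le m_t\Big(\frac{F(m')}{m'}+u_t\eta\Big)=\eta m_t^2+m_t\frac{R(m')}{m'}\le F(m_t).
\]
This proves~\eqref{eq:inv}. By the scalar form of the observation on the leak, truncating $b_{t+1}$ at $2\bar m$ does not increase its distance from $\bar m$. Hence $\|\kappa^j_t-1\|_t^2\le F(\bar m)/\bar m^2\le\eta+250/T$, as required.

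\paragraph{Property (c).}
Suppose that $G_t(y)$ and $G_t(y')$ hold. Write $\nabla g=|g(y)-g(y')|$, evaluate all other quantities at $y$, and let $\beta_j=P\,d(y,y')/\ell_j$. We claim that for a large constant $C$,
\[
\nabla b^j_s,\ \nabla\kappa^j_s\le C\beta_j\qquad\text{for all }s\ge t.
\]
This gives $\nabla\Psi_t\le CwTP\,d(y,y')$, which is (c). We use downward induction on $j$, starting from $\nabla\kappa^{w+1}=0$. The claim is trivial if $\beta_j>1/32$, and in particular for $j=1$.

Otherwise, let $e_s=\nabla u_s+\nabla(v_s/\bar m_s)$. Apply Lemma~\ref{lem:clock}(b) to $\lambda^j$ and $\lambda^{j-1}$; it is trivial for $\lambda^w$. Substitute $\lambda(y')\le\lambda(y)+\nabla\lambda$ and absorb the last term into the left side. Since $\nabla\bar m_s=O(\beta_j)$, we get
\begin{equation}\label{eq:err}
\sum_{s\in I}e_s\le O(\beta_j)\Big(1+\sum_{s\in I}(u_s+v_s)\Big)\qquad\text{for every interval }I\subseteq[t,N].
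\end{equation}
Fix $s_0\ge t$, and let $\omega_s=\prod_{s_0\le i<s}f_i$ for $s\ge s_0$. Then $\sum_s\omega_su_s\le c_{s_0}\le4$ and $\sum_s\omega_sv_s\le2\sum_s\omega_s(1-f_s)\le2$. As $\omega$ is nonincreasing from $1$, it is an average of indicators of intervals. So~\eqref{eq:err} gives $\sum_s\omega_se_s=O(\beta_j)$.

The function $H$ above satisfies $|H(c)-H(c')|\le(1-u_s(c-3)_+)\,|c-c'|$ on $[0,4]$. Therefore $\nabla c_s\le f_s\nabla c_{s+1}+O(e_s)$, and unrolling gives $\nabla c_{s_0}=O(\beta_j)$ for every $s_0\ge t$. Consequently,
\[
\nabla b_s\le f_s\nabla b_{s+1}+O(e_s+\beta_ju_s)+u_s\nabla\kappa^{j+1}_s .
\]
Unrolling again yields $\nabla b_{s_0}\le O(\beta_j)+4C\beta_{j+1}$. Then $\nabla\kappa^j_s\le2\nabla b_{s+1}+O(\beta_j)\le O(\beta_j)+C\beta_j/2$. The hidden constants do not depend on $C$, so the claim follows.
\end{proof}

Duality turns Lemma~\ref{lem:hindsight} into an algorithm for short request sequences.

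\begin{lemma}\label{lem:finite}
For every $n\ge2$ there is a lazy fractional algorithm of mass $k=(1+\epsilon)h$ whose cost on any sequence of at most $n$ requests is
\[
O(\epsilon^{-2})\cdot\big(\log^2\Delta\cdot\log\log(n\Delta)\cdot\OPT+h\Delta\log\Delta\big).
\]
\end{lemma}

\begin{proof}
A lazy algorithm assigns to each sequence a measure on its points and $o$, and the requirements are closed conditions on finitely many such measures at a time. By compactness, we may assume that $\X$ is finite. Repeating the last request, we may assume that there are exactly $n$ requests. Fractional algorithms form a convex set on which the cost is convex. So by the minimax theorem, it suffices to bound the expected cost for a known distribution of sequences.

Allow the algorithm to leave a deficit at the request, at a penalty of $2\Delta$ per unit. This does not help it, since a round trip costs no more. By LP duality, the optimal expected cost is
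\[
\E\sum_ta_t-k\cdot\mathrm{val}
\]
for some adapted multipliers $a_t\in[0,2\Delta]$. Here $\mathrm{val}\ge0$ is the best expected profit of one online server that starts at $o$, earns $a_t$ for being at $r_t$ at time $t$, and pays for its movement. That is, $\mathrm{val}=\E\varphi_1(o)$, where $\varphi_{n+1}=0$ and
\[
\varphi_t(y)=\max_z\big\{a_t\one\{z=r_t\}+\E_t\varphi_{t+1}(z)-d(y,z)\big\}.
\]
These functions are $1$-Lipschitz. The rewards $\alpha_t=\varphi_t-\E_t\varphi_{t+1}$ lie in $[0,2n\Delta]$ and satisfy $\alpha_t(r_t)\ge a_t$. Splitting each step into $\lceil2n\Delta\rceil$ equal parts gives a reward process with $N=n\lceil2n\Delta\rceil$. Apply Lemma~\ref{lem:hindsight} with $\delta=\epsilon/2$, and let $\rho$ be the Lipschitz constant in part (c).

Sum part (a) along the paths of the $h$ servers of a lazy optimal solution. One of them is at $r_t$ throughout step $t$. So by (b), the left side has expectation at least $(1-\delta)\,\E\sum_ta_t$. On the right side, the rewards of $o$ contribute $h\cdot\mathrm{val}$, and the terms $\Psi$ telescope except at moves.

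Step $t$ has at most one move, and it is between two of the points $o,r_1,\ldots,r_t$. These points are known at that time, so their events in (c) all hold with probability at least $1-(n+1)/N^2$. The expected number of moves to which (c) does not apply is thus at most $1$. Therefore
\[
(1-\delta)\,\E\sum_ta_t\le h\cdot\mathrm{val}+\rho\,\E\,\OPT+(h+1)\max\Psi .
\]
Since $h\le(1-\delta)k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(a)]
We absorb the additive term by ignoring cheap requests, as in~\cite{CC26}. Run the algorithm of Lemma~\ref{lem:finite} with parameter $\epsilon/3$, and pass a request to it only if its mass there is below $1-\epsilon/3$. Divided by $1-\epsilon/3$, its measure serves all requests and has mass at most $(1+\epsilon)h$. After $n$ passed requests the \emph{phase} ends: all mass returns to $o$ and the algorithm restarts.

A complete phase costs at least $n\epsilon/3$. The optimum for its requests, started at $o$, exceeds the cost of the overall optimum during the phase by at most $h\Delta$. Choose $n=\mathrm{poly}(h\Delta/\epsilon)$ so large that all resulting additive terms, and the cost of returning to $o$, sum to at most $n\epsilon/6$. They are then absorbed at the loss of a constant factor, except in the last phase.
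\end{proof}

It remains to round. We sample independent servers from the fractional solution and repair the rare shortages on a random tree. Only the repairs suffer the distortion of the tree. We use two known results about $8$-HSTs, that is, trees whose leaves have equal depth and whose edge lengths shrink by a factor $8$ per level.
\begin{description}
\item[Online embedding~\cite{Bar96,IMSZ10}:] Any $n$ points of $\X$ that arrive online can be placed at the leaves of an $8$-HST of depth $O(\log\Delta)$, so that no distance shrinks and each grows by a factor $O(\log n\log\Delta)$ in expectation.
\item[Online rounding~\cite{BBMN15}:] A sequence of measures of fixed integer mass on the leaves of an $8$-HST can be rounded online to random integral measures, in which every subtree holds the floor or the ceiling of its mass. The expected transport cost grows by a constant factor.
\end{description}
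In the first result, we may fix a complete $n$-ary tree in advance, so that only the placement is random. The second is stated for mass at most $1$ per leaf, and extends to larger masses by splitting leaves. By adding a large integer to every leaf, it also applies to bounded signed measures.

\begin{proof}[Proof of Theorem~\ref{thm:upper}(b)]
Let $x$ be the measure maintained by the algorithm of part (a) with $\epsilon=1$. Its mass is $2h$. Each phase starts and ends with all mass at $o$ and uses $\mathrm{poly}(h\Delta)$ points. Embed these points online in a tree of depth $D=O(\log\Delta)$. Let $K$ be a large integer fixed below. Run $2Kh$ independent particles that follow the transport of $x$, so that each has law $x/2h$. Their expected cost is $K$ times the cost of $x$.

\paragraph{The repair.}
For a node $v$, let $x_v$ be the mass and $p_v$ the number of particles below $v$. Define its \emph{need} by $e_v=(2x_v-1)_+$; a similar superadditive function is used in~\cite{BCLLM18}. The needs of the children of $v$ sum to at most $e_v$. We choose targets $y_v\ge e_v$ from the top, starting with $2Kh$ at the root. The children $c$ of $v$ get
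\[
y_c=\max\{\theta p_c,\ e_c\},
\]
where $\theta\in[0,1]$ is the largest number with $\sum_cy_c\le y_v$. The remainder is parked at an extra leaf attached below $v$. In $\X$, this leaf stands for the first point placed below $v$.

The targets minus the particles form a signed measure with subtree totals $g_v=y_v-p_v$. Round it online and add it to the particles. The result is a configuration of $2Kh$ servers. It serves the request, whose leaf has need at least $1$. Transport cost is a norm on signed measures, so we pay the cost of the particles plus $O(\sum_v\len(v)\int|dg_v|)$ in expectation, where $\len(v)$ is the length of the edge above $v$. At the ends of a phase $g=0$, so the tree can be replaced for free.

\paragraph{Cost of the repair.}
Interpolate each step of $x$ linearly over a unit of time. Let each particle jump at an independent uniform time, and pause the time to interpolate this jump linearly as well. The targets then change continuously and piecewise smoothly. Put $\beta_c=1$ if $\theta p_c<e_c$, and $\beta_c=1-\theta$ otherwise. For the children $c$ of any node $v$,
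\begin{equation}\label{eq:repair}
\sum_c|dg_c|\le|dg_v|+2\sum_c\beta_c\big(|dp_c|+2|dx_c|\big).
\end{equation}
Indeed, $dg_c$ is a term of size at most $\beta_c(|dp_c|+2|dx_c|)$, plus $p_c\,d\theta$ if $\theta p_c\ge e_c$. The latter terms have a common sign, and they vanish unless $\theta<1$, in which case $\sum_cg_c=g_v$. Since edge lengths shrink geometrically, \eqref{eq:repair} bounds the cost of the repair by
\[
O\Big(\sum_c\len(c)\int\beta_c\big(|dp_c|+|dx_c|\big)\Big).
\]

Condition on the tree, on the time, and on the jump in progress, if there is one. The other particles are independent with law $x/2h$. Call a node $v$ \emph{poor} if fewer than $2e_v$ of them lie below it. This requires $x_v>1/2$, so by a Chernoff bound it has probability $e^{-\Omega(K)}$. Let $s_v$ be the total need of the poor children of $v$ divided by $e_v$, or $0$ if $e_v=0$. Then $\E s_v\le e^{-\Omega(K)}$.

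Suppose that $v$ is not poor, that $y_v\ge ap_v$ for some $a\le1$, and that $a'=a-s_v/2\ge1/2$. Then
\[
\sum_c\max\{a'p_c,e_c\}\le a'p_v+s_ve_v\le ap_v\le y_v,
\]
so the children of $v$ have $\theta\ge a'$. Now fix $c$ and let $S$ be the sum of $s_v$ over its proper ancestors. If $S\le1$ and no node on the path to $c$ is poor, induction gives $\theta\ge1-S/2\ge1/2$ at $c$, and hence $\beta_c\le S$. In all other cases $\beta_c\le1$. It follows that $\E\beta_c\le O(D)\,e^{-\Omega(K)}$.

Averaging over the embedding, the repair costs $O(KD\log(h\Delta)\log\Delta)\,e^{-\Omega(K)}$ times the cost of $x$. This factor is at most $1$ for some $K=O(\log\log(h\Delta))$. We thus use $2Kh$ servers and lose a factor $O(K)$ against part~(a).
\end{proof}

\section{Conclusions}

Up to doubly logarithmic factors, the worst-case competitive ratio against weak adversaries is the square of the number of distance scales, once $h\ge2^{\mathrm{polylog}\,\Delta}$. General metrics are therefore strictly harder than HSTs of the same aspect ratio.

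The lower bound holds for the $\infty$-server problem, but our upper bound still depends on $h$. For fractional algorithms, the factor $\log\log h$ arises only in Lemma~\ref{lem:clock}, where nearby points have to agree on when to be paid. We do not know whether it is necessary. Our algorithms are also neither deterministic nor efficient.

Finally, our results do not determine the ratio as a function of $h$ alone when the aspect ratio is unrestricted. The offline servers in our construction move in many directions at once, and providing these directions requires a number of servers that is superpolynomial in $\Delta$.

\end{document}
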